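\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\G{\mathcal G}
\def\phi{\varphi}
\def\eps{\varepsilon}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\x{\times}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PGL}{PGL}

\title[Fibred knots of least volume in their concordance class]{On fibred knots of least volume in\\ their concordance class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $K$ be a fibred knot whose Alexander polynomial is irreducible and whose roots satisfy no multiplicative relation other than reciprocity. We show that $K$ has the least simplicial volume among all knots topologically concordant to it, fibred or not. In particular, a concordance class contains only finitely many such knots. As an application, we find strongly quasipositive fibred knots which share one Seifert form and lie at cobordism distance one from each other, while the least volume in their concordance classes tends to infinity.
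\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction and summary of results}

By a theorem of Baker, the slice-ribbon conjecture implies that concordant strongly quasipositive fibred knots are isotopic \cite{Bak}. Misev put this prediction to the test by constructing infinitely many such knots with one and the same Seifert form, any two of which cobound a surface of genus one \cite{Mis}. What tells these knots apart is hyperbolic geometry. One would therefore like to know whether hyperbolic geometry obstructs concordance.

Two questions of Gordon suggest that it does \cite[\S 6]{Gor}. Does a knot which is minimal under ribbon concordance lie below every knot in its concordance class? Is simplicial volume monotone under ribbon concordance? If both answers are positive, then a minimal knot has the least volume in its class. The first question contains the slice-ribbon conjecture. We prove the predicted inequality unconditionally, for most fibred knots in the sense of the following condition on the Alexander polynomial.

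Call a fibred knot of genus $g\geq 1$ \emph{generic} if its Alexander polynomial $\Delta$ is irreducible over $\Q$ and has roots $\nu_1^{\pm1},\ldots,\nu_g^{\pm1}$ with $\nu_1,\ldots,\nu_g$ multiplicatively independent. For each $g\geq 2$, this holds for a set of density one among the monic Alexander polynomials of degree $2g$. It also holds whenever $\Delta(t)$ or $\Delta(-t)$ is a Salem polynomial (see Section~\ref{sec:further}). The monodromy of a generic fibred knot is pseudo-Anosov by the homological criterion \cite[Lemma~5.1]{CB}, so the knot is hyperbolic.

Knots may lie in arbitrary integral homology spheres. Two knots are \emph{concordant} if they cobound a locally flat annulus in a topological homology cobordism. This includes smooth and topological concordance in $S^3\x[0,1]$. We write $\|J\|$ for the simplicial volume of the exterior of $J$. If $J$ is hyperbolic, then $\vol(J)=v_3\|J\|$, where $v_3$ is the volume of the regular ideal tetrahedron.

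\begin{theorem} \label{thm1}
Let $K$ be a generic fibred knot. Every knot $J$ concordant to $K$ satisfies
\[ \|J\|\ \geq\ \|K\|. \]
\end{theorem}

Nothing is assumed about $J$ or about the concordance. When both knots are generic, the inequality applies in both directions.

\begin{corollary} \label{cor1}
Concordant generic fibred knots have equal volume. Each concordance class contains only finitely many generic fibred knots in $S^3$.
\end{corollary}

Volume has previously been compared along \emph{ribbon} concordances. Agol and Ren proved that it is monotone when the larger knot is fibred \cite{AR}. Baldwin, Hanselman and Sivek bounded the volume of the fibred predecessors of a knot in terms of its genus and arc index \cite{BHS}. Statements about an entire class are rarer. Lobb showed that $T(4,5)$ minimises Khovanov homology in its smooth concordance class \cite{Lob}. Mares, Nozaki and Taniguchi bounded the volume in the smooth homology cobordism class of a hyperbolic homology sphere, provided its holonomy is Galois conjugate to a representation singled out by instanton theory \cite[Theorem~1.3]{MNT}.

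Like theirs, our proof extends representations over a cobordism. The exterior of a ribbon concordance is built with as many relations as generators. In general there are more relations, and they show up as second homology in covers, so that Stallings' theorem \cite{St1} does not apply. We get around this in a polycyclic cover. There the monodromy stretches every cycle on the fibre, until any finite set of cycles can be detected by cocycles with disjoint supports. Products of such cocycles vanish, and so do all obstructions. The algebraic setting is that of Cochran, Orr and Teichner \cite{COT}. The final averaging over an amenable deck group goes back to Gromov \cite{Gro}, and is also used in \cite{AR}.

Baker, Futer, Purcell and Schleimer showed that fibred knots with a fixed Seifert form can have arbitrarily large volume \cite{BFPS}. Combining Theorem~\ref{thm1} with Misev's construction, we obtain large volume which no concordance can remove.

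\begin{corollary} \label{cor2}
There exist strongly quasipositive fibred knots $K_n\subset S^3$, $n\in\N$, such that
\begin{enumerate}
\item every $K_n$ has the Seifert form of the pretzel knot $P(-2,3,7)$,
\item $K_i\#(-K_j)$ has smooth and topological four-ball genus one for $i\neq j$,
\item every knot concordant to $K_n$ has simplicial volume at least $n$.
\end{enumerate}
\end{corollary}

Misev's original knots have cyclotomic Alexander polynomial and are not covered by Theorem~\ref{thm1}. Nor do we prove that $K$ is the only hyperbolic knot of least volume in its class.

\section{Cycles in a nilpotent cover} \label{sec:cycles}

Fix a generic fibred knot $K$ of genus $g$, with fibre $F$ and meridian $\mu$. Let $W$ be the exterior of a concordance from $K$ to $J$. This is a compact oriented four-manifold with the homology of a circle and the homotopy type of a finite complex. Its boundary is the union of the knot exteriors $E_K$ and $-E_J$ along a torus.

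Choose a base point on $\partial F$, and set $\Gamma=\pi_1F$, $H=H_1(F;\Z)$ and $\ell=[\partial F]\in\Gamma$. Let $\widetilde W$ be the infinite cyclic cover of $W$, and $G'=\pi_1\widetilde W$. The letter $t$ stands for conjugation by $\mu$ and for all maps it induces. On $\Gamma$ it is the monodromy, and $t(\ell)=\ell$.

Suppose that $\Pi$ is a finitely generated torsion-free nilpotent quotient of $G'$ to which $t$ descends. It defines a regular cover $\widehat W$ of $W$ with polycyclic deck group $\G=\Pi\rtimes\langle\mu\rangle$. The preimage of $E_K$ is $\widehat F\x\R$, where $\widehat F$ is the $\Pi$-cover of $F$, possibly disconnected. The ring $\Q[\Pi]$ is a Noetherian domain. We denote its division ring of fractions by $D$ and its standard involution by $a\mapsto a^*$. We abbreviate $D\otimes_{\Q[\Pi]}H_*(\widehat W;\Q)$ to $H_*(\widehat W;D)$.

Let $S\subset F$ be a rose with $2g$ petals onto which $F$ retracts, chosen so that $\ell$ is the standard product of commutators. Put
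\[ C=C_1(\widehat S;\Q)=\Q[\Pi]^{2g},\qquad E=H_1(\widehat F;\Q)=\ker\partial\subset C. \]
The monodromy acts semilinearly on the left module $C$ through its Fox matrix, which is invertible over $\Z[\Pi]$. On $E$ this is the action of the deck transformation $\mu$. Let $\lambda\in C$ be the lift of $\ell$, so that $t\lambda=\lambda$.

The intersection form $\langle x,y\rangle=\sum_{h\in\Pi}(x\cdot hy)\,h$ on $E$ satisfies $\langle ax,by\rangle=a\langle x,y\rangle b^*$. Counting intersections of $S$ with a transverse copy of itself, we can express it by a matrix $\Omega$ over $\Z[\Pi]$ whose augmentation is the intersection matrix of $F$. A subspace $\Lambda$ of $D\otimes E\subset D^{2g}$ is \emph{invariant} if $t\Lambda=\Lambda$, and \emph{isotropic} if the form vanishes on it.

The first lemma is a fibred version of the self-annihilation theorem in \cite{COT}.

\begin{lemma} \label{lem:iso}
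The space $H_*(\widehat W;D)$ has finite dimension over $D$. The kernel $\Lambda$ of $D\otimes E\to H_1(\widehat W;D)$ is invariant and isotropic.
\end{lemma}

\begin{proof}
The group $\G$ is poly-(torsion-free abelian). For such a group, a finite free $\Q[\G]$-complex which is acyclic after augmentation has torsion homology \cite[Proposition~2.10]{COT}. Applied to the pair $(W,\mu)$, this shows that $H_*(\widehat W;\Q)$ is a torsion $\Q[\G]$-module. Thus $H_*(\widehat W;D)$ is a finitely generated torsion module over the skew Laurent ring $D[\mu^{\pm1}]$, and has finite dimension. Invariance of $\Lambda$ is clear.

Extend the projection $\widehat F\x\R\to\R$ to a $\G$-equivariant height function on $\widehat W$. Choose a basis of $\Lambda$ consisting of cycles in $\widehat F\x\{0\}$ which bound rational chains with heights in some interval $[-c,c]$. Let $x$ and $y$ be members of this basis, let $\Sigma_x$ be the chain bounded by $x$, and let $n>2c+1$.

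The translates of the basis by $\mu^{n}$ span $\Lambda$, as do those by $\mu^{-n}$. Hence there is a nonzero $q\in\Q[\Pi]$ such that $qy\x\{\pm n\}$ bounds a chain with heights within $c$ of $\pm n$. Cap off $qy\x[-n,n]$ with these two chains and push the resulting cycle $\Sigma$ off the boundary. Since $[\Sigma]$ is torsion and $\Q[\G]$ is a domain, the equivariant intersection number of $\Sigma$ with the relative cycle $\Sigma_x$ is zero. The $\Pi$-translates of $\Sigma_x$ miss the two caps. The $\Q[\Pi]$-component of this intersection number is therefore $\pm q\langle y,x\rangle$, and $\langle y,x\rangle=0$.
\end{proof}

We now choose the cover. It is important that $\ell$ survives in it.

\begin{lemma} \label{lem:group}
There is a quotient $\Pi$ as above, with a $t$-invariant central subgroup $Z$, such that the following hold.
\begin{enumerate}
\item The group $P=\Pi/Z$ is free abelian, the characteristic polynomial of $t$ on $P$ is a power of $\Delta$, and $H$ embeds in $P$.
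\item The action of $t$ on $Z$ is unipotent, with infinite cyclic fixed subgroup $\langle z\rangle$. The image of $[\Gamma,\Gamma]$ lies in $\langle z\rangle$, and $\ell$ maps to $z^e$ with $e\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\Delta$ is irreducible, Lemma~\ref{lem:iso} for the trivial group shows that $H$ embeds in $N=H_1(\widetilde W;\Q)$. By the Wang sequence, $t-1$ is invertible on $N$ and on $H_2(\widetilde W;\Q)$.

Let $\mathfrak a$ be the $\Delta$-primary summand of $N$, and $\mathfrak c$ the $(t-1)$-primary summand of $\bigwedge^2\mathfrak a$. The commutator $\ell$ defines a nonzero $t$-fixed element $\omega\in\bigwedge^2H$, which lies in $\mathfrak c$. Divide $\mathfrak c$ by an invariant subspace which is maximal among those not containing $\omega$, and keep the name $\mathfrak c$. Its fixed vectors are now the multiples of $\omega$. Turn $\mathfrak a\oplus\mathfrak c$ into a Lie algebra, with $\mathfrak c$ central and with the projection $\bigwedge^2\mathfrak a\to\mathfrak c$ as bracket.

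Let $\mathfrak n$ be the rational Malcev Lie algebra of $G'/[G',[G',G']]$. Its abelianisation is $N$, and its derived algebra is the cokernel of the natural map $H_2(G';\Q)\to\bigwedge^2N$. Since $H_2(G';\Q)$ is a quotient of $H_2(\widetilde W;\Q)$, the $(t-1)$-primary summand of $\mathfrak n$ equals that of $\bigwedge^2N$. Send this summand to $\mathfrak c$ by projection, send the $\Delta$-primary summand to $\mathfrak a$ by abelianisation, and send all others to zero. The result is a $t$-equivariant homomorphism of Lie algebras. Let $\Pi$ be the image of $G'$ in $\exp(\mathfrak a\oplus\mathfrak c)$, and $Z=\Pi\cap\exp\mathfrak c$.

The group $P\subset\mathfrak a$ is a finitely generated $\Z[t^{\pm1}]$-module, annihilated by a power of $\Delta$. The extreme coefficients of $\Delta$ are units, so $P$ is finitely generated as a group. It follows that $P\rtimes\langle\mu\rangle$ is finitely presented, whence $Z$ is finitely generated over $\Z[t^{\pm1}]$. As $t$ is unipotent on $Z$, this group is finitely generated too. Finally, $t$ is semisimple on $\bigwedge^2H\otimes\Q$, so it fixes the image of $[\Gamma,\Gamma]$ in $\mathfrak c$ pointwise.
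\end{proof}

From now on, $\Pi$, $Z$ and $P$ are as in Lemma~\ref{lem:group}. We shall repeatedly use that
\begin{equation} \label{eq:roots}
\parbox{0.8\textwidth}{every root of $\Delta$ is an eigenvalue of $t$ on every nonzero $t$-invariant subgroup of $P$.}
\end{equation}

\begin{lemma} \label{lem:abelian}
For the cover with group $P$ in place of $\Pi$, every invariant isotropic subspace has dimension at most one.
\end{lemma}

\begin{proof}
Suppose there is one of dimension $k\geq2$. Let $\sigma\in\bigwedge^k\Z[P]^{2g}$ be its Pl\"ucker vector, normalised to have coprime coordinates. Then $t\sigma=\pm h\sigma$ for some $h\in P$. Evaluate at the character $\exp w$, for $w\in\Hom(P,\C)$. This makes $\sigma$ an entire function with values in $\bigwedge^kH_\C$, where $H_\C=H\otimes\C$, and
\[ T(w)\,\sigma(w\circ t)=\pm \exp(w(h))\,\sigma(w). \]
Here $T(w)$ is the $k$-th exterior power of the Fox matrix, so $T(0)$ is the action of $t$ on $\bigwedge^kH_\C$.

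Let $V$ be the generalised $\nu_1$-eigenspace of $w\mapsto w\circ t$. By \eqref{eq:roots}, distinct elements of $P$ define distinct linear forms on $V$. Their exponentials are linearly independent, so $\sigma|_V\neq0$. Let $\sigma_d$ be its lowest nonzero homogeneous term, of degree $d$. Then $T(0)\sigma_d(w\circ t)=\pm\sigma_d(w)$. On polynomials of degree $d$ on $V$, substitution of $w\circ t$ has the single eigenvalue $\nu_1^d$. Since $T(0)$ is semisimple, all values of $\sigma_d$ lie in its eigenspace for the eigenvalue $\pm\nu_1^{-d}$.

Pick $w\in V$ with $\sigma_d(w)\neq0$. As a limit of the decomposable vectors $s^{-d}\sigma(sw)$, it represents a $k$-dimensional subspace $\Lambda_0\subset H_\C$. This subspace is $t$-invariant, and $t$ has determinant $\pm\nu_1^{-d}$ on it. The subspaces represented by $\sigma(sw)$ and $\sigma(-sw)$ are orthogonal with respect to $\Omega(sw)$, and both tend to $\Lambda_0$ as $s\to0$. So $\Lambda_0$ is isotropic for the intersection form of $F$.

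Consequently, $\Lambda_0$ is spanned by eigenvectors for $k$ distinct roots of $\Delta$, no two of which are inverse to each other. One of them is $\nu_j^{\pm1}$ with $j\neq1$, and their product is $\pm\nu_1^{-d}$. This contradicts multiplicative independence.
\end{proof}

\begin{lemma} \label{lem:inj}
For the cover with group $\Pi$, the map $D\otimes E\to H_1(\widehat W;D)$ is injective.
\end{lemma}

\begin{proof}
Put $\overline\Pi=\Pi/\langle z\rangle$, a torsion-free nilpotent group. Divisibility by the central element $z-1$ defines a discrete valuation on $D$, whose residue ring is the ring of fractions $\overline D$ of $\Q[\overline\Pi]$. A subspace $\Lambda\subset D^{2g}$ reduces to a subspace $\overline\Lambda\subset\overline D^{2g}$ of the same dimension. Every vector of $\overline\Lambda$ has a nonzero multiple which is the reduction of an element of $\Lambda\cap C$. If $\Lambda$ is an invariant isotropic space of cycles, then so is $\overline\Lambda$.

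Let $\Lambda$ be the kernel in question. In the $\overline\Pi$-cover, $\lambda$ is a cycle, represented by a boundary component. We claim that $\lambda\notin\overline\Lambda$. Otherwise, there is a cycle
\[ x=a\lambda+(z-1)w\in\Lambda,\qquad a\in\Q[\Pi],\quad w\in C,\quad \bar a\neq0. \]
From $\partial\lambda=z^e-1$ we get $\partial\bar w=-e\bar a$. Regard $w$ as a class in $H_1(\widehat F,\partial\widehat F;\Q)$, where $\lambda$ vanishes. Then $\langle x,x\rangle=\langle x,w\rangle(z^{-1}-1)$. The reduction of $\langle x,w\rangle$ is
\[ \bar a\langle\lambda,\bar w\rangle=\pm\bar a(\partial\bar w)^*=\mp e\,\bar a\bar a^*\neq0. \]
This contradicts Lemma~\ref{lem:iso} and proves the claim.

The boundary cycle $\lambda$ is $t$-fixed and orthogonal to all cycles. Hence $\overline\Lambda+\overline D\lambda$ is invariant and isotropic, of dimension $\dim\Lambda+1$. Since $t$ is unipotent on $Z$, we can pass from $\overline\Pi$ to $P$ by successively killing $t$-fixed central elements, keeping all quotients torsion-free. Reducing as above at each step, we arrive at the situation of Lemma~\ref{lem:abelian}. Thus $\Lambda=0$.
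\end{proof}

Next we study how the monodromy stretches cycles. Fix a norm on $P\otimes\R$. The \emph{support} $\supp x\subset P$ of a chain $x\in C$ is the image of the set of elements of $\Pi$ occurring in its coordinates. There is a finite set $Q\subset P$ such that
\begin{equation} \label{eq:prop}
\supp(t^{\pm1}x)\subset t^{\pm1}(\supp x)+Q\qquad\text{for all }x\in C.
\end{equation}

By Kronecker's theorem and reciprocity, $\Delta$ has roots both inside and outside the unit circle. Let $P^+\subset P\otimes\R$ be the sum of the generalised eigenspaces for eigenvalues of modulus greater than one, with a norm for which $t^{-1}$ is a strict contraction. The equivariant projection $\psi:P\to P^+$ is injective by \eqref{eq:roots}.

For $x\neq0$, \eqref{eq:prop} shows that the finite sets $t^{-n}\psi(\supp t^nx)$ form a Cauchy sequence in the Hausdorff metric, with geometrically decreasing steps. Let $L(x)\subset P^+$ be their limit, and put $L(0)=\emptyset$. There is a constant $c$, independent of $x$, such that
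\begin{equation} \label{eq:haus}
L(x)\text{ and }\psi(\supp x)\text{ have Hausdorff distance at most }c.
\end{equation}
Moreover, $L(tx)=tL(x)$, $L(hx)=\psi(h)+L(x)$ for $h\in\Pi$, and $L(x+y)\subset L(x)\cup L(y)$. The same definitions apply to the $P$-cover.

\begin{lemma} \label{lem:infinite}
For every nonzero $x\in E$, the set $L(x)$ is infinite.
\end{lemma}

\begin{proof}
Call a cycle \emph{concentrated} if its limit set $L$ is a single point. We first find the concentrated cycles in the $P$-cover. Let $x,y$ be two of them, and $h\in P$. If $L(x)\neq L(hy)$, then $t^nx$ and $t^n(hy)$ have distant supports for large $n$, so $x\cdot hy=0$. As $\psi$ is injective, $\langle x,y\rangle$ is a multiple of a single group element. Its augmentation is the intersection number of the projections of $x$ and $y$ to $F$. These are null-homologous, because $H$ embeds in $P$. Hence $\langle x,y\rangle=0$.

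The concentrated cycles thus span an invariant isotropic subspace. It contains $\lambda$, so by Lemma~\ref{lem:abelian} it is the line through $\lambda$. The first two coordinates of $\lambda$ are $1-b_1$ and $a_1-1$ for independent elements $a_1,b_1\in H$, and these are coprime. Every concentrated cycle is therefore of the form $a\lambda$ with $a\in\Q[P]$. Since $L(a\lambda)=\psi(\supp a)$, the coefficient $a$ is a nonzero multiple of a group element.

Now return to the $\Pi$-cover and suppose that $x\neq0$ has finite $L(x)$. Keeping only its part in one component of $\widehat S$ and translating, we may assume that its coordinates lie in $\Q[\Pi_0]$, where $\Pi_0$ is the image of $\Gamma$. For large $n$, the points of $t^nL(x)$ are far apart, and \eqref{eq:haus} splits $t^nx$ into nonzero chains $y_j$, one near each point. Their boundaries have disjoint supports, so each $y_j$ is a cycle. Furthermore, $L(y_j)$ lies within $2c$ of the $j$-th point and is contained in $t^nL(x)\cup\bigcup_{i\neq j}L(y_i)$. So $y_j$ is concentrated, and we replace $x$ by $y_j$.

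By Lemma~\ref{lem:group}, $\Pi_0$ is an extension of $H$ by a $t$-fixed central group $\langle z_0\rangle$, and $\ell=z_0^{e_0}$ with $e_0\neq0$. Dividing $x$ by $z_0-1$ does not change the supports of its iterates. We may thus assume that its reduction $\bar x$ modulo $z_0-1$ is nonzero. Then $\bar x$ is a concentrated cycle in the $P$-cover. By the first part, $x=a\lambda+(z_0-1)w$, where $a$ has nonzero augmentation. Taking boundaries gives $\partial\bar w=-e_0\bar a$. This is absurd, since boundaries have augmentation zero.
\end{proof}

For $x\in C$ and $p\in\Q[\Pi]$, let $xp$ be obtained by multiplying each coordinate of $x$ by $p$ on the right.

\begin{lemma} \label{lem:spread}
Let $U\subset E$ be a finite-dimensional $\Q$-subspace, $0\neq p\in\Q[\Pi]$, and $k,r\in\N$. For all large $n$ and every nonzero $x\in U$, the support of $(t^nx)p$ contains $k$ points at mutual distances greater than $r$.
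\end{lemma}

\begin{proof}
For an open ball $I\subset P^+$, the cycles $x\in U$ with $L(x)\cap I=\emptyset$ form a subspace. Given $k$ balls with disjoint closures, the set of those $x$ for which $L(x)$ meets all of them is therefore Zariski open. By Lemma~\ref{lem:infinite}, these open sets cover $U\setminus\{0\}$, and finitely many of them suffice. Hence there is an $\eps>0$ such that $L(x)$ contains $k$ points at mutual distances at least $\eps$, for all nonzero $x\in U$. By \eqref{eq:haus}, $\supp t^nx$ contains $k$ points whose mutual distances tend to infinity with $n$, uniformly in $x$.

It remains to show that every point of $\supp t^nx$ is within a uniformly bounded distance of $\supp((t^nx)p)$. Consider the homomorphisms $\theta:P\to\R$ for which $\theta\circ t^n$ tends to zero, necessarily exponentially. By \eqref{eq:roots} they have no common kernel, so we can choose an injective one. By \eqref{eq:prop},
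\[ \supp t^nx\subset t^n(\supp x)+Q+tQ+\ldots+t^{n-1}Q. \]
So $\theta$ is bounded on these supports, uniformly in $n\geq0$ and $x\in U$.

Write $y=t^nx$, and decompose $y=\sum_b y_b$ and $p=\sum_a p_a$ according to images in $P$. Let $a_0$ minimise $\theta$ on $\supp p$. For $b\in\supp y$, the component of $yp$ over $b+a_0$ is
\[ y_b\,p_{a_0}+\sum_{a\neq a_0}y_{b+a_0-a}\,p_a, \]
and its first term is nonzero. Either $b+a_0\in\supp(yp)$, or $\supp y$ contains a point $b+a_0-a$ with $a\in\supp p\setminus\{a_0\}$. In the second case we move to that point. This lowers $\theta$ by at least a positive constant depending only on $p$ and $\theta$, so it can happen only a bounded number of times.
\end{proof}

\section{Flat connections and volume}

A \emph{flat connection} on a CW complex, over a commutative $\C$-algebra $R$, is a homomorphism to $\PGL_2(R)$ from the fundamental groupoid based at the vertices. On a complex made of simplices, this is a labelling $\gamma$ of the edges such that $\gamma_{01}\gamma_{12}=\gamma_{02}$ on each triangle. Unless stated otherwise, $R=\C$. We write $\mathfrak g$ for the Lie algebra of $\PGL_2(\C)$.

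\begin{proposition}
Let $B_K\subset B$ be finite complexes with a map $(B,B_K)\to(\widehat W,\widehat F\x\R)$. Every flat connection on $B_K$ which is pulled back from a flat bundle on $\widehat F\x\R$ is a limit of restrictions of flat connections on $B$.
\end{proposition}

\begin{proof}
The space $\widehat F\x\R$ deformation retracts onto the graph $\widehat S$. After attaching a mapping cylinder to $B_K$ and $B$, we may assume that $B_K$ deformation retracts onto a finite subgraph $A\subset\widehat S$, on which the given map is the inclusion. A flat connection on $B_K$ is then determined by its restriction to $A$, up to a gauge transformation at the other vertices. It suffices to show that the restrictions to $A$ of flat connections on $B$ are dense in the variety of all connections on $A$. This variety is a power of $\PGL_2(\C)$. The restrictions form a constructible subset, so Zariski density is enough.

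Let $X$ be a finite simplicial complex which is homotopy equivalent to $W$ and contains a subdivision of $S$. Its covers are denoted by $\widetilde X$ and $\widehat X$. We shall prove the following.

\medskip
\noindent\emph{Claim. For every $m\geq1$ and $\xi\in C^1(A;\mathfrak g)$, there is a flat connection on $\widehat X$ over $\C[s]/(s^{m+1})$ whose restriction to $A$ is congruent to $\exp(s\xi)$ modulo $s^2$.}
\medskip

Granting this, suppose that a nonzero regular function $f$ vanishes on all restrictions. After replacing $f$ by a power, the Nullstellensatz makes this true over every $\C$-algebra. Let $f_m$ be the lowest nonzero homogeneous term of $f\circ\exp$. We have $m\geq1$, since the trivial connection is flat. Pulling back the connections of the claim to $B$ gives $f_m(\xi)=0$ for all $\xi$, a contradiction.

\medskip
\noindent\emph{Step 1: admissible cochains.} Choose a bi-invariant order on $\Pi$. The formal series $\sum_{h\in\Pi}c_hh$ with complex coefficients and well-ordered support form the Malcev--Neumann division ring $\mathcal O$, which contains $D$. Call a complex cochain $u$ on $\widehat X$ \emph{admissible} if
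\[ \sum_{h\in\Pi}u(h\sigma)\,h^{-1}\in\mathcal O\qquad\text{for every simplex }\sigma. \]
This is a condition on the support of $u$, so it passes to cochains with smaller support. For a subcomplex $Y\subset\widetilde X$ with preimage $\widehat Y$, the admissible cochains on $\widehat Y$ form the complex $\Hom_{\Q[\Pi]}(C_*(\widehat Y;\Q),\mathcal O)$. Its cohomology is $\Hom_D(H_*(\widehat Y;D),\mathcal O)$.

By Lemma~\ref{lem:iso}, there is a finite subcomplex $Y_0\subset\widetilde X$, containing $S$, such that $H_2(\widehat Y_0;D)$ maps onto $H_2(\widehat X;D)$. Choose finite subcomplexes $Y_0\subset Y_1\subset\ldots\subset Y_m$ such that the kernel of $H_1(\widehat Y_i;D)\to H_1(\widehat X;D)$ dies in $\widehat Y_{i+1}$. For admissible cochains, we then have:
\begin{enumerate}
\item[(a)] a $2$-cocycle on $\widehat X$ which vanishes on $\widehat Y_0$ is a coboundary;
\item[(b)] the restriction to $\widehat Y_i$ of a $1$-cocycle on $\widehat Y_{i+1}$ extends to a cocycle on $\widehat X$.
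\end{enumerate}

\medskip
\noindent\emph{Step 2: cocycles with disjoint supports.} By Lemma~\ref{lem:inj}, the inclusion $D\otimes E\subset D^{2g}$ extends to a linear map $H_1(\widehat X;D)\to D^{2g}$. Represent it by a $\Q[\Pi]$-linear cocycle $C_1(\widehat X;\Q)\to D^{2g}$. Multiplying on the right by a common denominator $p\neq0$, we obtain a cocycle $\kappa$ which takes values in $\Q[\Pi]^{2g}$ on $\widehat Y_m$ and satisfies $\kappa(x)=xp$ for $x\in E$.

For $h\in\Pi$ and $1\leq i\leq2g$, let $u_{i,h}$ be the coefficient of $h$ in the $i$-th coordinate of $\kappa$, expanded in $\mathcal O$. This is an admissible cocycle on $\widehat X$. On $\widehat Y_m$, its support is the $h$-translate of a fixed finite set of edges. Hence there is an $r\in\N$ with the following property: if the images of $h$ and $h'$ in $P$ are more than $r$ apart, then no triangle of $\widehat Y_m$ has both an edge in the support of $u_{i,h}$ and an edge in the support of $u_{i',h'}$, and no edge of $\widehat Y_m$ lies in both supports. We then call the two cocycles \emph{distant}.

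Let $U=H_1(A;\Q)\subset E$ and $k=\dim U$. Choose $n$ as in Lemma~\ref{lem:spread}, for distance $2r$. Among the $u_{i,h}$, we select pairwise distant cocycles $u_1,\ldots,u_k$ whose restrictions to $t^nU$ are linearly independent. Suppose that fewer than $k$ have been selected, and let $x\in U$ be nonzero with $t^nx$ in their common kernel. The support of $(t^nx)p$ contains $k$ points more than $2r$ apart, and each cocycle selected so far is located within $r$ of at most one of them. Over one of the remaining points, there is a cocycle $u_{i,h}$ which does not vanish on $t^nx$. We select it next.

\medskip
\noindent\emph{Step 3: extension to higher order.} Let $\zeta_1,\ldots,\zeta_k\in\mathfrak g$ be arbitrary, and put $\xi_1=\sum_j u_j\zeta_j$. On each triangle of $\widehat Y_m$, at most one summand is nonzero. So $\exp(s\xi_1)$ is flat on $\widehat Y_m$ to all orders in $s$. On $\widehat X$, it is flat modulo $s^2$.

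Let $1\leq i<m$. Suppose we have found admissible $\mathfrak g$-valued cochains $\xi_2,\ldots,\xi_i$, vanishing on $\widehat Y_{m-i+1}$, such that
\[ \gamma=\exp(s\xi_1+\ldots+s^i\xi_i) \]
is flat on $\widehat X$ modulo $s^{i+1}$. Modulo $s^{i+2}$, we can write $\gamma_{01}\gamma_{12}\gamma_{02}^{-1}=\exp(s^{i+1}o)$. The cochain $o$ is the usual obstruction cocycle for lifting through a central extension. It is admissible, because it vanishes on every triangle on whose edges $\gamma$ is trivial. It also vanishes on $\widehat Y_{m-i+1}$.

By (a), $o=\delta\eta$ for an admissible cochain $\eta$, which is a cocycle on $\widehat Y_{m-i+1}$. By (b), we may subtract a cocycle on $\widehat X$ so that $\eta$ vanishes on $\widehat Y_{m-i}$. Setting $\xi_{i+1}=-\eta$ completes the induction step. We obtain a flat connection on $\widehat X$ over $\C[s]/(s^{m+1})$ with linear term $\xi_1$.

Pull this connection back by the deck transformation $\mu^n$. Since $\mu^nx$ is homologous to $t^nx$, the pull-backs of $u_1,\ldots,u_k$ restrict to a basis of $H^1(A;\C)$. For suitable $\zeta_j$, the linear term is thus cohomologous to $\xi$ on $A$. A gauge transformation makes it equal to $\xi$ there, and the claim follows.
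\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Fix a point $o\in\mathbb H^3$. Given a flat connection $\gamma$ and a $3$-simplex $\sigma$, let $v_\gamma(\sigma)$ be the signed volume of the geodesic simplex with vertices $o$, $\gamma_{01}o$, $\gamma_{02}o$, $\gamma_{03}o$. The cochain $v_\gamma$ is a cocycle. It is bounded by $v_3$ and depends continuously on $\gamma$.

Identify $E_K$ with the complement of a horospherical cusp neighbourhood in the hyperbolic knot complement. Choosing a positive orthonormal frame at each point turns the holonomy into a flat connection $\gamma_K$ on the singular simplices of $E_K$. For this connection, $v_{\gamma_K}(\sigma)$ is the volume of the straightening of $\sigma$.

Let $\eps>0$. As the boundary of $E_J$ is a torus, there is a real relative fundamental cycle $z_J$ of $E_J$ with
\[ \|z_J\|_1<\|J\|+\eps\qquad\text{and}\qquad\|\partial z_J\|_1<\eps, \]
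by Gromov's equivalence theorem \cite[Corollary~6]{BBF}. Choose a relative fundamental cycle $z_K$ of $E_K$ with $\partial z_K=\partial z_J$. Straighten $z_K$ and cone its boundary to the cusp. This gives an ideal fundamental cycle, whose total signed volume is $\vol(K)$ (compare \cite[\S 6.5]{Thu}). Each cone has volume at most $v_3$, so
\[ v_{\gamma_K}(z_K)\geq\vol(K)-v_3\eps. \]

The cycle $z_K-z_J$ represents the fundamental class of $\partial W$, and hence equals $\partial w$ for a singular chain $w$ in $W$. Lift the simplices of $w$, $z_K$ and $z_J$ to $\widehat W$. For a finite set $\Phi\subset\G$, let $w^\Phi$, $z_K^\Phi$ and $z_J^\Phi$ be the sums of the $\Phi$-translates of the lifted chains. The error term
\[ \rho^\Phi=\partial w^\Phi-z_K^\Phi+z_J^\Phi \]
is the sum of the $\Phi$-translates of one chain which projects to zero in $W$. That chain is a finite linear combination of differences $\sigma-h\sigma$ with $h\in\G$. Since $\G$ is amenable, there is a nonempty F\o lner set $\Phi$ with $\|\rho^\Phi\|_1\leq\eps|\Phi|$.

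Let $B$ be the finite complex formed by all simplices of these chains and their faces. Let $B_K$ be the subcomplex formed by those of $z_K^\Phi$. The pull-back of $\gamma_K$ to $B_K$ assigns the volume $|\Phi|\,v_{\gamma_K}(z_K)$ to $z_K^\Phi$. By the proposition, there is a flat connection $\gamma$ on $B$ with
\[ v_\gamma(z_K^\Phi)\geq|\Phi|\,(\vol(K)-v_3\eps-\eps). \]
On the other hand, $v_\gamma$ vanishes on $\partial w^\Phi$, so
\[ v_\gamma(z_K^\Phi)=v_\gamma(z_J^\Phi)-v_\gamma(\rho^\Phi)\leq v_3\,|\Phi|\,(\|J\|+2\eps). \]
Divide by $|\Phi|$ and let $\eps$ tend to zero. This gives $v_3\|K\|=\vol(K)\leq v_3\|J\|$.
\end{proof}

\setcounter{corollary}{0}
\begin{corollary}
Concordant generic fibred knots have equal volume. Each concordance class contains only finitely many generic fibred knots in $S^3$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm1} in both directions. By the theorem of J\o rgensen and Thurston, only finitely many hyperbolic three-manifolds have a given volume \cite[Chapters~5 and~6]{Thu}. A knot in $S^3$ is determined up to mirror image by its complement \cite{GL}.
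\end{proof}

\section{Families of fibred knots with large concordance volume}

We use Misev's method of plumbing along different arcs in one homology class \cite{Mis}. To force the volume up, we stack curves on distinct fibres, as in \cite{Bak2}. The Dehn twist along a curve $a$ is denoted by $\tau_a$.

\begin{corollary}
There exist strongly quasipositive fibred knots $K_n\subset S^3$, $n\in\N$, such that
\begin{enumerate}
\item every $K_n$ has the Seifert form of the pretzel knot $P(-2,3,7)$,
\item $K_i\#(-K_j)$ has smooth and topological four-ball genus one for $i\neq j$,
\item every knot concordant to $K_n$ has simplicial volume at least $n$.
\end{enumerate}
\end{corollary}

\begin{proof}
The fibre $F$ of $K=P(-2,3,7)$ is the plumbing of ten positive Hopf bands along the tree $E_{10}$, and $\Delta(-t)$ is Lehmer's polynomial \cite{Hir}. This is a Salem polynomial, so $K$ is generic.

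Let $\beta,\alpha,\beta',\alpha'$ be the cores of the last four bands on the longest arm of the tree, starting at the leaf. Then $F$ arises from the plumbing $\Sigma$ of the nine bands other than $\beta$ by plumbing along an arc $\delta\subset\Sigma$. Its monodromy is $\phi=\tau_\beta h$, where $h$ is the monodromy of $\Sigma$. We may order the nine twists of $h$ so that those in the bipartition class of $\alpha$ and $\alpha'$ are applied first.

Let $c,c'\subset\Sigma$ be the boundaries of regular neighbourhoods of $\alpha\cup\beta'$ and $\beta'\cup\alpha'$. Each bounds a one-holed torus, and so determines a plane in $H_1(F)$. If two such curves can be made disjoint, their planes are equal or intersect trivially. The plane of $c$ meets each of the planes of $c'$, $\tau_\beta(c)$ and $h(c)$ in a line. For the last one, observe that $h_*\alpha=\alpha\pm\beta'$, while $\alpha'$ has coefficient $\pm1$ in $h_*\beta'$. Thus $c$ intersects $c'$, $\tau_\beta(c)$ and $h(c)$ essentially.

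For odd $k$, let $c_1,\ldots,c_k$ be the alternating sequence $c,c',\ldots,c$, and put $f=\tau_{c_k}^m\cdots\tau_{c_1}^m$. Plumb a positive Hopf band to $\Sigma$ along $f(\delta)$, and call the boundary $K_{k,m}$. This knot is fibred \cite{St2} and strongly quasipositive \cite{Rud}. The arcs $f(\delta)$ and $\delta$ are homologous relative to their endpoints, so $K_{k,m}$ has the Seifert form of $K$, as in \cite[proof of Theorem~1]{Mis}. In particular, it is generic. Each $K_{k,m}$ is one saddle move away from $\partial\Sigma$, so any two of them cobound a smooth surface of genus one.

The monodromy of $K_{k,m}$ is
\[ f\tau_\beta f^{-1}h=\tau_{c_k}^m\cdots\tau_{c_1}^m\;\tau_{\tau_\beta(c_1)}^{-m}\cdots\tau_{\tau_\beta(c_k)}^{-m}\;\phi. \]
Its exterior is therefore a Dehn filling of the manifold $M_k$ obtained from $E_K$ by drilling out these $2k$ curves, placed in this order on distinct fibres. Curves on neighbouring fibres intersect essentially. This includes the pair which is adjacent across the monodromy, namely $\tau_\beta(c)$ and $\phi(c)=\tau_\beta h(c)$.

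We check that $M_k$ is hyperbolic. It is irreducible, and it is not Seifert fibred, since it has the hyperbolic filling $E_K$. Put an incompressible torus in minimal position with respect to the $2k$ drilled fibres. They cut it into annuli in the product regions between them. Each annulus is either vertical, or parallel to an annular neighbourhood of a drilled curve in its fibre. An annulus of the second kind cannot be adjacent to a vertical one, because neighbouring curves intersect. So either the torus consists of two annuli around one drilled curve, or all its pieces are vertical. In the latter case it defines a $\phi$-periodic curve, which is parallel to $\partial F$. In both cases the torus is peripheral, and Thurston's hyperbolisation theorem applies.

As $M_k$ has $2k+1$ cusps, its volume is at least $(2k+1)v_3$ \cite{Ada}. By the hyperbolic Dehn filling theorem \cite{Thu}, $\vol(K_{k,m})$ tends to $\vol(M_k)$ as $m\to\infty$. Among the $K_{k,m}$, we can thus choose knots $K_n$ with $\|K_n\|\geq n$ and strictly increasing volumes. Theorem~\ref{thm1} gives (3). By Corollary~\ref{cor1}, no two of them are topologically concordant, which gives (2).
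\end{proof}

\section{Further properties of generic fibred knots} \label{sec:further}

\begin{enumerate}
\item Suppose that $\Delta$ is irreducible and has exactly two roots off the unit circle, as for Salem polynomials. Then the knot is generic. Indeed, given a relation $\prod\nu_i^{a_i}=1$, move $\nu_j$ off the circle by a Galois automorphism and take absolute values, to find $a_j=0$. Examples are $4_1$, $6_2$ and $P(-2,3,7)$.

\item Suppose that $g\geq2$, that $\Delta$ is irreducible, and that some Galois automorphism inverts one of the $\nu_i$ and fixes the others. By transitivity there is such an automorphism for each index $j$, so a relation gives $\nu_j^{2a_j}=1$. The Galois group does not act freely on the roots, so it is not abelian and no root is a root of unity. Hence the knot is generic. An example is $6_3$.

\item For $g\geq 2$, write $\Delta=1+a_1u+\ldots+a_{g-1}u^{g-1}\pm u^g$ with $u=t-2+t^{-1}$. Over $\Q(a_1,\ldots,a_{g-1})$ this polynomial is irreducible, and the inertia group along the divisor $\Delta(-1)=0$ provides an automorphism as in (2). By Hilbert's irreducibility theorem, (2) applies to a set of integer coefficient vectors of density one. Every one of these polynomials belongs to a fibred knot in $S^3$ \cite{Bur}.

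\item A knot in $S^3$ with the same $0$-surgery as a generic fibred knot is fibred \cite{Gab} and has the same Alexander polynomial. By Corollary~\ref{cor1}, any infinite family of knots sharing such a $0$-surgery meets infinitely many topological concordance classes. Annulus twists of $6_3$ were studied by Abe and Tagami from the point of view of the slice-ribbon conjecture \cite{AT}.

\item Simplicial volume is additive under connected sum. If $K_n$ from Corollary~\ref{cor2} is concordant to a sum of knots of simplicial volume at most $v$, where $v>0$, then this sum has at least $n/v$ summands.

\item The proof of the proposition works for every connected complex linear algebraic group in place of $\PGL_2(\C)$. Apart from the hyperbolicity of $K$, genericity enters only through the irreducibility of $\Delta$, the existence of a root off the unit circle, and Lemma~\ref{lem:abelian}. For the Seifert form of $T(2,2g+1)$, the monodromy has finite order on $H$, and the stretching argument of Lemmas~\ref{lem:infinite} and~\ref{lem:spread} would need a substitute.
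\end{enumerate}

\end{document}
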